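\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\Diff}{Diff}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmL}{Theorem}
\renewcommand{\thethmL}{\Alph{thmL}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{\Large Non-isotopic symplectic forms on the four-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
\textbf{Abstract.} We use a configuration space integral for bundles with closed fibres to show that the symplectic forms on the four-torus in any cohomology class of non-zero square fall into infinitely many isotopy classes. This disproves the torus case of the connectedness conjecture for symplectic forms on hyperk\"ahler surfaces.
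\end{abstract}

\section{Introduction}

For a closed manifold $M$ and a class $a\in H^2(M;\R)$, let $\cS_a$ be the space of symplectic forms representing $a$. Moser \cite{Mo65} showed that two forms lie in the same path component of $\cS_a$ exactly when an isotopy of $M$ carries one to the other, and McDuff \cite{McD87} found six-manifolds for which $\cS_a$ is disconnected. In dimension four, Donaldson \cite{Do99} introduced a gradient flow on $\cS_a$ with the aim of deforming every symplectic form on a hyperk\"ahler surface to a standard one (see also \cite{KS19}). This led to the conjecture that $\cS_a$ is connected when $M$ is the four-torus or a K3 surface and $a^2>0$. It is stated by Salamon in \cite{Sa13} and appears in the problem list \cite[Ch.~14]{MS17}.

The first closed four-manifolds with disconnected $\cS_a$ were found recently by Lin, Wu, Xie and Zhang \cite{LWXZ25}. They are irrational ruled surfaces, and the proof depends on the pseudoholomorphic spheres that these contain. A torus contains no such spheres, and to our knowledge the conjecture has remained open. We show that it fails for the torus.

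\medskip
We first describe the forms and the invariant that separates them. Put
\[X=\R^4/\Z^4,\qquad U=S^1\times(0,1)^3\subset X.\]
Every class $a\in H^2(X;\R)$ with $a^2\neq0$ contains a unique constant symplectic form $\omega$. A compactly supported diffeomorphism $f$ of $U$ extends by the identity to $X$, and we consider the form $f^*\omega\in\cS_a$.

The mapping torus of $f$ is a bundle $E\to S^1$ with closed fibre. Prigge \cite{Pr25} has extended Kontsevich's characteristic classes \cite{Ko94} to framed bundles with closed fibres. He integrates products of fibrewise propagators, whose exterior derivative is expressed through the cohomology of the fibre. We consider a similar integral for the theta graph, with flat line bundles as coefficients. The twisted cohomology of $X$ vanishes, so the propagators $\phi_1,\phi_2,\phi_3$ on the three edges are closed. If they agree on the boundary of the compactified configuration space $C(E)$ of two points, then the number
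\[\Theta(E)=\int_{C(E)}\phi_1\wedge\phi_2\wedge\phi_3\]
depends only on the bundle. It takes infinitely many values, and we show that different values give non-isotopic forms.

\begin{thmL}[Theorem \ref{Main}]\label{A}
For every $a\in H^2(T^4;\R)$ with $a^2\neq0$, the space $\cS_a$ has infinitely many path components.
\end{thmL}

\begin{rem}\leavevmode
\begin{itemize}
\item[(i)] In particular, Donaldson's flow on the torus cannot converge to the constant form for all initial conditions.
\item[(ii)] All our forms are pullbacks of $\omega$ by diffeomorphisms homotopic to the identity. We do not address uniqueness up to diffeomorphism, nor the case of K3 surfaces.
\end{itemize}
\end{rem}

The passage from bundles to symplectic forms is our second result, which holds for all homotopy groups.

\begin{thmL}[Theorem \ref{Injective}]\label{B}
For every constant symplectic form $\omega$ on $X$, the map
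\[\Diff_c(U)\longrightarrow\cS_{[\omega]},\qquad f\longmapsto f^*\omega,\]
is injective on $\pi_k$ for all $k\geq0$.
\end{thmL}

To prove it, we unwrap one circle factor of $X$ and take the commutator of a periodic diffeomorphism with a map that is the identity at one end and a deck transformation at the other. This cuts out a single period. If the deck transformation is switched on slowly, the commutator of a symplectomorphism is almost symplectic, and Moser's argument corrects it. After three steps we are on $S^1\times\R^3$, whose compactly supported symplectomorphisms are known.

\begin{rem}
Several ingredients are taken from earlier work. That $\pi_0\Diff_c(U)$ is infinite is a theorem of Budney and Gabai \cite{BG19} and of Watanabe \cite{Wa20}, and Theorem \ref{A} also follows from their result and Theorem \ref{B}. Sections \ref{Models}--\ref{Theta} give a direct proof on the closed fibre $X$. They use Watanabe's graph surgery \cite{Wa18,Wa20} in the form of \cite{BW23}, acyclic coefficients as in \cite{AS94,BC99}, and the localization of propagators due to Kuperberg--Thurston \cite{KT99} and Lescop \cite{Le04}. Splitting off a circle factor by a deck transformation is a classical device for automorphisms of high-dimensional tori (compare \cite{HS76,Ha78}). The new step is Proposition \ref{Slow}, which shows that this splitting respects symplectomorphisms.
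\end{rem}

\section{Preliminaries}

Homology and cohomology have real or flat coefficients. Homotopy groups are computed with smooth families over compact manifolds, and a family of compactly supported maps has a common compact support. Spheres $S^m$ have a base point $*$. The two points of $S^0$ have opposite orientations, so for every $m\geq0$ a form pulled back along a projection $Y\times S^m\to Y$ has integral zero.

\subsection{Configuration spaces with flat coefficients}

Let $E\to B$ be a bundle with closed oriented four-dimensional fibres. We write $C(E)$ for the spherical blow-up of the diagonal in $E\times_BE$. Its boundary $S(E)$ is the unit sphere bundle of the vertical tangent bundle. For a closed subset $K\subset E$, let $C(K)\subset C(E)$ be the preimage of $K\times_BK$, and let $S(K)=C(K)\cap S(E)$.

A flat line bundle $\chi$ on $E$ gives the flat bundle $L=\pi_1^*\chi^{-1}\otimes\pi_2^*\chi$ on $E\times_BE$, which is canonically trivial on the diagonal. The Leray spectral sequence of the blow-down map is a long exact sequence
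\begin{equation}\label{Gysin}
H^q(K\times_BK;L)\to H^q(C(K);L)\to H^{q-3}(K)\to H^{q+1}(K\times_BK;L),
\end{equation}
whose middle map is integration over the boundary spheres. In particular, the first map is an isomorphism for $q\leq2$.

We fix
\[(\lambda_1,\lambda_2,\lambda_3)=(2,\,3,\,1/6)\]
and let $\chi_i$ be the flat real line bundle on $X$ with holonomy $\lambda_i$ around the first circle factor and trivial holonomy around the others. Then $H^*(X;\chi_i^{\pm1})=0$, and $\chi_1\otimes\chi_2\otimes\chi_3$ is trivial.

A \emph{$U$-bundle} is a bundle with structure group $\Diff_c(U)$ over a closed oriented manifold $B$ of dimension at most one. Adding $(X\setminus U)\times B$ gives a bundle $E\to B$ with fibre $X$, and we always mean this closed version. Over each component of $B$, the end of the open bundle carries its fundamental group. Hence $\chi_i$ extends uniquely from $(X\setminus U)\times B$ to $E$. We write $L_i$ for the associated bundle on $E\times_BE$.

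\subsection{Symplectomorphisms with compact support}

Besides Moser's argument with parameters, we need one result from symplectic topology. Its proof uses Gromov's pseudoholomorphic curves \cite{Gr85}.

\begin{thm}[Evans \cite{Ev11}]\label{Evans}
The group of compactly supported symplectomorphisms of $\mathbb C^*\times\mathbb C\cong T^*S^1\times\R^2$ is weakly contractible.
\end{thm}

\section{Models for bundles}\label{Models}

We construct a sequence of $U$-bundles over $S^0\times S^1$. Each is obtained from the product bundle by two local modifications, one for each factor of the base.

\subsection{The local modifications}

Let $m\in\{0,1\}$. In the disc $D^3$ choose an interior point $p_0$ and a straight proper arc $P_1$. Let $P_2$ be a second straight proper arc if $m=0$, and a second interior point if $m=1$. We take $p_0,P_1,P_2$ disjoint and remove thin open neighbourhoods of $P_1$ and $P_2$ to obtain
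\[Z\simeq S^1\vee S^{m+1}.\]
Choose a smooth map $w:I\times S^m\to\operatorname{int}Z$ that equals $p_0$ near $\partial I\times S^m$ and on $I\times\{*\}$, and that represents the Whitehead product of the two spheres in $\pi_{m+1}(Z)$. For $m=0$ this is the commutator of the two circles. In both cases $w$ induces zero on reduced homology.

For small $\varepsilon>0$ define
\[\wt V=\{(p,t,b)\in Z\times I\times S^m:\ |p-w(t,b)|\geq\varepsilon\}.\]
This is a bundle over $S^m$ with fibres $V_b$, and we put $V=V_*$. The coordinate $\theta=p-w(t,b)$ near the removed tube identifies a neighbourhood of $\partial\wt V$ with the product of $S^m$ and a neighbourhood of $\partial V$. Each $V_b$ fibres over $I$, so
\[V_b\cong V\simeq S^2\vee S^1\vee S^{m+1}.\]
The three spheres are the meridians of $p_0,P_1,P_2$. Let $x_0,x_1,x_2$ be the dual basis of the reduced cohomology of $V$.

Let $\wh V$ be the quotient of $\wt V$ by the projection $\partial V\times S^m\to\partial V$. A form on $\wt V$ is \emph{local} if near the boundary it is pulled back along the projection that forgets $S^m$. Local forms compute the cohomology of $\wh V$ (Lemma \ref{deRham}).

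\begin{lem}\label{Local}\leavevmode
\begin{itemize}
\item[(i)] The classes $x_i$ extend to $\wh V$ in such a way that $\int_{\wt V}x_0x_1x_2=\pm1$.
\item[(ii)] We have $H^*(\wh V)\cong H^*(V)\oplus H^*(\wh V,V)$, and $H^q(\wh V,V)\cong H^{q-m}(V,\partial V)$ vanishes for $q<m+2$.
\item[(iii)] If a cycle $c$ in $\partial V$ bounds in $V$, then $c\times S^m$ bounds in $\wt V$.
\end{itemize}
\end{lem}

\begin{proof}
Represent $x_1,x_2$ by closed forms $\alpha_1,\alpha_2$ on $Z$ with disjoint supports that miss a neighbourhood of $p_0$, and pull them back to $Z\times I\times S^m$. Since $w$ is zero on reduced homology, we have $\alpha_i=dH_i$ on the solid tube $|\theta|\leq2\varepsilon$, with $H_i$ vanishing near $t\in\partial I$ and for $b=*$. Choose cut-off functions $\rho_1,\rho_2$ of $\theta$ that are supported in this tube and equal to $1$ near $|\theta|\leq\varepsilon$, with $\rho_1=1$ near the support of $\rho_2$. The forms
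\[x_i=\alpha_i-d(\rho_iH_i),\qquad i=1,2,\]
are closed and vanish near the removed tube. They are therefore local.

For $x_0$, pull back the unit area form of $S^2$ along $\theta/|\theta|$. This form is local except near $\partial Z\times I\times S^m$. There it is the pullback along $\mathrm{id}\times w$ of a closed form on the product of a collar of $\partial Z$ with the rest of $Z$. By the K\"unneth formula, it differs from the pullback along $\mathrm{id}\times p_0$ by the differential of a form that vanishes near $t\in\partial I$ and for $b=*$. Cutting off this primitive and subtracting its differential makes $x_0$ local.

The form $x_1$ vanishes near the support of $\rho_2$, and $\alpha_1\wedge\alpha_2=0$. Hence $x_1\wedge x_2=-d(\rho_1H_1\wedge\alpha_2)$. The form $H_1\wedge\alpha_2$ is closed on the solid tube and vanishes near $t\in\partial I$, so Stokes' theorem gives
\[\int_{\wt V}x_0x_1x_2=\pm\int_{|\theta|=\varepsilon}x_0\wedge H_1\wedge\alpha_2=\pm\int_{I\times S^m}H_1|_{\theta=0}\wedge w^*\alpha_2 .\]
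The last integral computes the cup product of the two generators in the mapping cone $S^1\times S^{m+1}$ of $w$. It equals $\pm1$, which proves (i).

By (i), the restriction $H^*(\wh V)\to H^*(V)$ is onto. The complement $\wh V\setminus V$ is diffeomorphic to $\R^m\times\operatorname{int}V$, and $H^q(V,\partial V)\cong H_{4-q}(V)$ vanishes for $q<2$. This proves (ii).

For (iii), write $c$ as the boundary of a relative cycle that is Poincar\'e dual to $x\in H^*(V)$. The Poincar\'e dual of a local extension of $x$ is a relative cycle in $\wt V$ whose boundary is homologous to $\pm c\times S^m$.
\end{proof}

From now on we write $V_m,\wt V_m,\wh V_m$ to indicate the value of $m$.

\subsection{Surgery along a theta graph}

Choose disjoint balls $O_1,O_2,O_3\subset U$. In $O_e$ take a standard Hopf link consisting of a $2$-sphere $\Sigma_e$ and a circle $\gamma_e$. Let $D_0,D_1\subset U$ be disjoint balls, each a thin neighbourhood of a tripod with one foot in each $O_e$. The feet are placed so that the link meets
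\begin{itemize}
\item $D_0$ in an arc of $\gamma_1$, a disc of $\Sigma_2$ and a disc of $\Sigma_3$;
\item $D_1$ in an arc of $\gamma_2$, a disc of $\Sigma_1$ and an arc of $\gamma_3$.
\end{itemize}
Identify $D_m$ with $D^3\times I$ so that these pieces become $\{p_0\}\times I$, $P_1\times I$ and $P_2\times I$, in this order. We arrange that a small closed neighbourhood $Q_m$ of $D_m\cup O_1\cup O_2\cup O_3$ is a ball, and that $Q_0\cup Q_1$ is a thickened theta graph whose edges pass through the $O_e$.

Fix an integer $k$. By winding the legs of $D_0$ around the circle factor of $U$, we can arrange that for suitable trivializations of $\chi_i$ over $Q_0$ and $Q_1$ the transition function on $O_e$ is
\begin{equation}\label{Labels}
\lambda_i^{k_e},\qquad (k_1,k_2,k_3)=(0,1,k).
\end{equation}

Now perform surgery on all six spheres, using tubular neighbourhoods that meet $D_m$ in the model tubes. Surgery on $\Sigma_e$ adds a summand $S^1\times S^3$ to $O_e$. Surgery on $\gamma_e$, with either framing, removes it again. Thus $O_e$ and $Q_m$ are again balls, and the result is again $X$. We keep the same names for them. The part of $D_m$ outside the tubes is a copy of $V_m$ in the interior of $Q_m$.

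Replacing $V_0$ by $\wt V_0$ and $V_1$ by $\wt V_1$ gives a bundle
\[E=E(k)\longrightarrow S^0\times S^1.\]
Its fibre over $(b_0,b_1)$ is obtained by surgery on the same link, with arcs of $\gamma_1$ and $\gamma_2$ replaced by the graphs of the paths $w(\cdot,b_0)$ and $w(\cdot,b_1)$ of the two models.

\begin{lem}\label{Bundle}
The bundle $E(k)$ is a $U$-bundle. In the fibre $X$ over the base point, the meridian of $\gamma_e$ bounds a chain in $O_e$ that meets the meridian of $\Sigma_e$ transversely in one point.
\end{lem}

\begin{proof}
All modifications take place in a compact subset of $U$. It therefore suffices to identify the fibres over $(b_0,*)$ with $U$ relative to infinity. Over these points $\gamma_2$ and $\gamma_3$ are unchanged. Surgery on them and on the three $2$-spheres gives $U\#(S^1\times S^3)$, in which the meridians of $\Sigma_2$ and $\Sigma_3$ are null-homotopic. The modified circle $\gamma_1$ is thus homotopic to the original one. Homotopic circles in a four-manifold are isotopic, so the last surgery gives $U$.

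For the second claim, take the $3$-disc spanning $\Sigma_e$, puncture it where it meets $\gamma_e$, and cap it off inside the surgery tube of $\Sigma_e$. Then slide its boundary along the tube of $\gamma_e$ to the given meridian.
\end{proof}

Let $E_m\to S^m$ be the restriction of $E$ obtained by fixing the other parameter at its base point. For a ball $Q\subset X$ with $V_m$ in its interior, let $\wt Q\subset E_m$ be the bundle obtained from $Q$ by replacing $V_m$ with $\wt V_m$. Its fibres are homology balls. For $m=1$ they are diffeomorphic to $Q$. For $m=0$, Lemma \ref{Local}(iii) shows that the surjections from $H_*(\partial V)$ to $H_*(V)$ and $H_*(V_b)$ have the same kernel, and the claim follows from the Mayer--Vietoris sequence. The trivialization of $\chi_i$ over $Q_m$ extends over $\wt Q_m$.

\section{Propagators for bundles}

\begin{defn}
Let $E$ be a $U$-bundle. A \emph{propagator} for $\chi_i$ is a closed form $\phi_i\in\Omega^3(C(E);L_i)$ with integral $1$ over each fibre of $S(E)\to E$. Propagators $\phi_1,\phi_2,\phi_3$ form a \emph{matched triple} if their restrictions to $S(E)$ are equal.
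\end{defn}

The boundary value of a propagator is what produces the tadpole terms in \cite{Pr25}. For a matched triple these terms drop out, and no framing is needed.

\begin{lem}\label{Unique}
Propagators exist and are unique up to exact forms. The manifold $X$, as a bundle over a point, has a matched triple.
\end{lem}

\begin{proof}
The fibres of $E\times_BE$ have no cohomology with coefficients in $L_i$, so $H^*(E\times_BE;L_i)=0$. The first claim follows from \eqref{Gysin}.

Let $X^\circ$ be the blow-up of $X$ at $0$. Since $H^4(X^\circ,\partial X^\circ;\chi_i)=0$, the unit volume form of $\partial X^\circ=S^3$ extends to a closed form on $X^\circ$ with values in $\chi_i$. Pull these three forms back along the map $C(X)\to X^\circ$ given by $(x,y)\mapsto y-x$.
\end{proof}

We now return to $E=E(k)$. Let $F_m\subset C(E)$ be the closed set of configurations with no point in the interior of $\wt V_m$. A neighbourhood of $F_m$ is a product with $S^m$. We call a form on $C(E)$ \emph{local} if, for $m=0$ and $m=1$, it is pulled back near $F_m$ along the projection that forgets $S^m$. Let $\wh C$ be the quotient of $C(E)$ obtained by forgetting $S^m$ on $F_m$ for both $m$. More generally, a hat denotes the image of a subspace in this quotient, or in the analogous quotient of $E$. Local forms compute the cohomology of $\wh C$ and of $\wh S(E)$ (Lemma \ref{deRham}).

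\begin{lem}\label{Slices}
Let $P$ be $V_m$ or a closed ball in $Q_m$ containing $V_m$, and let $y\in X\setminus P$. Every class in $H^*(\wh C;L_i)$ restricts to zero on $\wh P\times\{y\}$ and on $\{y\}\times\wh P$.
\end{lem}

\begin{proof}
The first restriction factors through $\wh P\times(X\setminus P)\subset\wh C$. The space $X\setminus P$ is connected and $\chi_i$ is non-trivial on it, so $H^0(X\setminus P;\chi_i)=0$. Now apply the K\"unneth formula. The second case is symmetric.
\end{proof}

\begin{prop}\label{Matched}
The bundle $E(k)$ has a matched triple of local propagators.
\end{prop}

\begin{proof}
\emph{Step 1: one modification.} Fix $i$ and $m$, and put $K=X\setminus\operatorname{int}V_m$. The space $\wh C(E_m)$ is the pushout of
\[C(E_m)\longleftarrow C(K)\times S^m\longrightarrow C(K).\]
Let $u\in H^3(C(E_m);L_i)$ be the class of a propagator, and let $\sigma$ generate the reduced cohomology of $S^m$. On $C(K)\times S^m$ we can write
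\[u=u'\times1+u''\times\sigma,\qquad u''\in H^{3-m}(C(K);L_i).\]
We claim that $u''=0$. Its integral over the boundary spheres vanishes, so by \eqref{Gysin} it is pulled back from $K\times K$. Acyclicity and excision give
\[H_q(K;\chi_i^{\pm1})\cong H_{q+1}(V_m,\partial V_m).\]
Thus the twisted homology of $K$ is spanned by cycles in $\partial V_m$ that bound in $V_m$. Take two such cycles $c,c'$ and push $c'$ into the interior of $K$. By Lemma \ref{Local}(iii), $c\times S^m$ bounds a chain in $\wt V_m$, and this chain is disjoint from $c'$. Hence $c\times c'\times S^m$ bounds in $C(E_m)$, and $u''$ vanishes on $c\times c'$. The claim follows from the K\"unneth formula. By the Mayer--Vietoris sequence, $u$ descends to $\wh C(E_m)$.

\smallskip
\emph{Step 2: both modifications.} The spaces $\wh C(E_0)$ and $\wh C(E_1)$ intersect in $C(X)$, where the two classes agree by Lemma \ref{Unique}. They therefore come from a class on the union. The complement of this union in $\wh C$ consists of two copies of
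\[(\wh V_0\setminus V_0)\times(\wh V_1\setminus V_1).\]
By Lemma \ref{Local}(ii), its compactly supported cohomology vanishes in degrees below $5$. So the class extends to $u_i\in H^3(\wh C;L_i)$.

\smallskip
\emph{Step 3: boundary classes near one modification.} Put $Q=Q_m$, and now let $K=Q\setminus\operatorname{int}V_m$. All coefficients are trivialized over $\wt Q$, so we can form
\[u=u_i-u_j\in H^3(\wh C(\wt Q)).\]
We show that $u$ vanishes on $\wh S(\wt Q)$.

The fibres of $\wt Q$ are homology balls, so the fibres of $C(\wt Q)$ have the cohomology of $S^3$. The integral of $u$ over the boundary spheres is zero. Hence $u$ vanishes on $C(\wt Q)$, and so on $C(K)$. The Mayer--Vietoris sequence of the pushout, with connecting map $\delta$, gives
\[u=\delta(\kappa\times\sigma),\qquad \kappa\in H^{2-m}(C(K))=H^{2-m}(K\times K).\]
Choose a slightly smaller ball $P\subset\operatorname{int}Q$ with $V_m$ in its interior, and a point $y\in Q\setminus P$. The corresponding connecting map
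\[H^{2-m}(P\setminus\operatorname{int}V_m)\longrightarrow H^3(\wh P)\]
is injective, because $H^2(\wt P)=0$. Lemma \ref{Slices} therefore shows that $\kappa$ vanishes on $K\times\{y\}$ and on $\{y\}\times K$.

If $m=1$, this means $\kappa=0$. If $m=0$, it means $\kappa\in H^1(K)\otimes H^1(K)$. In that case $H^1(K)\cong H_2(V_0)$ is one-dimensional by Alexander duality. The square of a class of degree one is zero, so $\kappa$ vanishes on the diagonal. In both cases, naturality of $\delta$ gives $u=0$ on $\wh S(\wt Q)$.

\smallskip
\emph{Step 4: matching.} The space $\wh S(E)$ is obtained from $S(X)$ by attaching $\wh S(\wt Q_m)$ along $S(Q_m)\simeq S^3$, for $m=0,1$. Since $H^2(S^3)=0$, a class of degree three on $\wh S(E)$ is determined by its restrictions to these three pieces. The classes $u_1,u_2,u_3$ agree on $S(X)$ by Lemma \ref{Unique}, and on the other two pieces by Step 3. Hence they agree on $\wh S(E)$.

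Represent the $u_i$ by closed local forms. Their boundary values differ by differentials of local forms on $S(E)$. Extend these primitives to local forms on $C(E)$, using Lemma \ref{deRham}, and subtract their differentials. The result is a matched triple.
\end{proof}

\section{The theta class}\label{Theta}

Let $E$ be a $U$-bundle over a closed oriented one-manifold, and suppose that it has a matched triple. The space $C(E)$ has dimension $9$, and $L_1\otimes L_2\otimes L_3$ is canonically trivial. So we can define
\[\Theta(E)=\int_{C(E)}\phi_1\wedge\phi_2\wedge\phi_3\in\R.\]

\begin{lem}\label{Invariant}
The number $\Theta(E)$ does not depend on the matched triple. In particular, it depends only on the isomorphism class of the $U$-bundle.
\end{lem}

\begin{proof}
By Lemma \ref{Unique}, a second matched triple has the form $\phi_i'=\phi_i+d\beta_i$. Consider the closed forms $\Phi_i=\phi_i+d(t\beta_i)$ on $C(E)\times I$. On $S(E)\times I$ we have
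\[\Phi_i=\psi+dt\wedge\beta_i,\]
where $\psi=(1-t)\phi_i+t\phi'_i$ does not depend on $i$. Since $\psi\wedge\psi=0$ and $dt\wedge dt=0$, the product $\Phi_1\wedge\Phi_2\wedge\Phi_3$ vanishes on $S(E)\times I$. Now apply Stokes' theorem.
\end{proof}

\begin{thm}\label{Value}
We have $|\Theta(E(k))|\to\infty$ as $k\to\infty$.
\end{thm}

\begin{proof}
We use the local triple of Proposition \ref{Matched}. On $F_m$ the integrand is pulled back along the projection that forgets $S^m$. The same holds on $F_0\cap F_1$, so $F_0\cup F_1$ contributes zero. What remains is
\[\Theta(E(k))=\pm\int_{\wt V_0\times\wt V_1}\phi_1\phi_2\phi_3\ \pm\int_{\wt V_1\times\wt V_0}\phi_1\phi_2\phi_3 .\]
By Lemma \ref{deRham}, the first integral depends only on the classes of the $\phi_i$ in $H^3(\wh V_0\times\wh V_1)$. Here we use the trivializations of $\chi_i$ over $Q_0$ and $Q_1$.

Relabel the classes of Lemma \ref{Local}(i) by the edges of the graph. Thus $\xi_e\in H^*(\wh V_0)$ and $\xi'_e\in H^*(\wh V_1)$ are dual to the meridians lying in $O_e$. The degrees of $\xi_1,\xi_2,\xi_3$ are $2,1,1$, and those of $\xi_1',\xi_2',\xi_3'$ are $1,2,2$.

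The components of $[\phi_i]$ in bidegrees $(3,0)$ and $(0,3)$ vanish by Lemma \ref{Slices}. Its restriction to $V_0\times V_1$ is determined by its integrals over products of meridians. By Lemma \ref{Bundle} and Stokes' theorem, such an integral is zero if the meridians lie in different balls $O_e$. If they lie in the same ball, it is the transition function \eqref{Labels} up to sign. Lemma \ref{Local}(ii) now gives
\[[\phi_i]=\sum_{e=1}^3\pm\lambda_i^{k_e}\,\xi_e\times\xi_e'+\zeta_i\times\xi_1',\qquad \zeta_i\in H^2(\wh V_0,V_0).\]

A non-zero term of $[\phi_1][\phi_2][\phi_3]$ of degree $4$ on $\wh V_0$ must contain $\xi_2$ and $\xi_3$ once each, together with $\xi_1$ or some $\zeta_i$. The class $\zeta_i$ lies in $H^2(V_b,\partial V_b)$ for the point $b\neq*$ of $S^0$. The product $\xi_2\xi_3$ vanishes on $V_b$, which is homotopy equivalent to a wedge of spheres. Hence $\zeta_i\xi_2\xi_3=0$. By Lemma \ref{Local}(i), the first integral is therefore a signed sum of the six products $\prod_i\lambda_i^{k_{\tau(i)}}$ with $\tau\in S_3$.

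The second integral is computed in the same way, with the transition functions inverted. Thus
\[\Theta(E(k))=\sum_{\tau\in S_3}\Big(\pm\prod_{i=1}^3\lambda_i^{k_{\tau(i)}}\pm\prod_{i=1}^3\lambda_i^{-k_{\tau(i)}}\Big).\]
The two terms containing $\lambda_3^{-k}$ add up to $6^k(\pm\frac12\pm\frac13)$, and all other terms are $O(3^k)$. Whatever the signs, $|\Theta(E(k))|\geq 6^{k-1}-O(3^k)$.
\end{proof}

\begin{cor}[\cite{BG19,Wa20}]\label{Infinite}
The group $\pi_0\Diff_c(U)$ is infinite. More precisely, $\Theta$ takes infinitely many values on mapping tori of elements of $\Diff_c(U)$.
\end{cor}

\begin{proof}
The number $\Theta(E(k))$ is the difference of the values of $\Theta$ on two $U$-bundles over $S^1$, so these values cannot lie in a finite set. Each such bundle is a mapping torus, and isotopic diffeomorphisms have isomorphic mapping tori.
\end{proof}

\section{Connection to symplectic forms}

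Fix a constant symplectic form $\omega$ on $\R^4$, and let $e_1,\dots,e_4$ be the standard basis. For $0\leq j\leq4$, let $\cD_j$ be the group of diffeomorphisms of $\R^4$ that
\begin{itemize}
\item commute with the translations by $e_1,\dots,e_j$, and
\item are the identity outside $\R^j\times[-R,R]^{4-j}$ for some $R$.
\end{itemize}
Let $\cG_j\subset\cD_j$ be the subgroup preserving $\omega$. For a compact family in $\cD_j$, the displacement $f(x)-x$ and the derivatives of $f^{\pm1}$ are uniformly bounded. Elements of $\cD_4$ descend to diffeomorphisms of $X$ that are homotopic to the identity.

Lifting to the universal cover identifies $\cD_1$ with $\Diff_c(\R^4/\Z e_1)$. Extending $e_1$ to a symplectic basis identifies $(\R^4/\Z e_1,\omega)$ with $T^*S^1\times\R^2$. Hence $\cG_1$ is weakly contractible by Theorem \ref{Evans}.

Let $\cD_i^\circ\subset\cD_i$ be the subgroup of elements supported in $\R^i\times(0,1)^{4-i}$. Conjugating by contractions of the last $4-i$ coordinates shows that this inclusion is a weak equivalence. Note that $\cD_1^\circ=\Diff_c(U)$. For $g\in\cD_i^\circ$ and $j\geq i$, let $g^{(j)}\in\cD_j$ be the product of the translates of $g$ by the lattice spanned by $e_{i+1},\dots,e_j$. These translates have disjoint supports. For $g\in\Diff_c(U)$, the map $g^{(4)}$ lifts the extension of $g$ to $X$.

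\medskip
Call a smooth non-decreasing function $r:\R\to[0,1]$ a \emph{ramp} if it is $0$ near $-\infty$ and $1$ near $+\infty$. For $j\geq1$, a ramp $r$ and $f\in\cD_j$, we define
\[\rho_r(x)=x+r(x_j)\,e_j,\qquad \partial_rf=f\circ\rho_r\circ f^{-1}\circ\rho_r^{-1}.\]

\begin{lem}\label{Unwrap}
This defines a map $\partial_r:\cD_j\to\cD_{j-1}$, whose homotopy class does not depend on $r$. For every compact family $g$ in $\cD_i^\circ$ with $i<j$, there is a ramp $r$ such that $\partial_rg^{(j)}=g^{(j-1)}$.
\end{lem}

\begin{proof}
The diffeomorphism $\rho_r$ commutes with the translations by $e_1,\dots,e_{j-1}$, and it preserves the coordinates $x_{j+1},\dots,x_4$. So $\partial_rf$ commutes with these translations and is the identity outside $\R^j\times[-R,R]^{4-j}$. For $x_j\ll0$ the map $\rho_r$ is the identity, and for $x_j\gg0$ it is the translation by $e_j$. Both commute with $f$. Since $f$ has bounded displacement, $\partial_rf$ is the identity for large $|x_j|$. Thus $\partial_rf\in\cD_{j-1}$. The homotopy class does not depend on $r$ because the ramps form a convex set.

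Now let $g$ be supported in $\epsilon<x_j<1-\epsilon$. Choose $r$ equal to $0$ on $(-\infty,-\epsilon]$ and to $1$ on $[\epsilon,\infty)$. Write $g^{(j)}=\prod_{n\in\Z}g_n$, where $g_n$ is the translate of $g^{(j-1)}$ by $ne_j$. Conjugation by $\rho_r$ fixes $g_n$ for $n<0$ and sends $g_n$ to $g_{n+1}$ for $n\geq0$. Hence
\[\rho_r\,g^{(j)}\rho_r^{-1}=\prod_{n\neq0}g_n,\]
and $\partial_rg^{(j)}=g_0=g^{(j-1)}$.
\end{proof}

The ramp in this computation is steep. For symplectomorphisms we use a shallow one.

\begin{prop}\label{Slow}
If $f$ is a compact family in $\cG_j$, then $\partial_rf$ is homotopic in $\cD_{j-1}$ to a family in $\cG_{j-1}$.
\end{prop}

\begin{proof}
By Lemma \ref{Unwrap} we may choose the ramp, and we take one with $r'\leq\delta$ for a small $\delta>0$. Then
\[\rho_r^*\omega=\omega+\eta,\qquad\eta=r'(x_j)\,dx_j\wedge\iota_{e_j}\omega .\]
Put $h=\partial_rf$. Since $f$ preserves $\omega$, we have
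\[h^*\omega=(\rho_r^{-1})^*\big(\omega+(f^{-1})^*\eta\big).\]
The derivative of $\rho_r^{-1}$ is within $\delta$ of the identity, and the derivatives of the family $f^{-1}$ are bounded. Therefore $|h^*\omega-\omega|\leq N\delta$ everywhere, for a constant $N$ that depends only on $\omega$ and the family. For small $\delta$, all the forms
\[\omega_t=(1-t)\,\omega+t\,h^*\omega,\qquad t\in[0,1],\]
are thus symplectic.

Let $H(x,s)=x+s(h(x)-x)$ be the linear homotopy from the identity to $h$. The one-form
\[\mu=\int_0^1\iota_{\partial_s}H^*\omega\,ds\]
satisfies $d\mu=h^*\omega-\omega$. It is invariant under the translations by $e_1,\dots,e_{j-1}$, and it vanishes outside the support of $h$. The vector field $Y_t$ defined by $\iota_{Y_t}\omega_t=-\mu$ has the same two properties. Its flow $\psi_t$ therefore exists for $t\in[0,1]$, lies in $\cD_{j-1}$, and satisfies $\psi_t^*\omega_t=\omega$. All of this depends smoothly on the parameters of the family. Hence $h\circ\psi_t$ is a homotopy from $h$ to a family in $\cG_{j-1}$.
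\end{proof}

\begin{thm}\label{Injective}
The map $\Diff_c(U)\to\cS_{[\omega]}$, $g\mapsto g^*\omega$, is injective on $\pi_k$ for all $k\geq0$.
\end{thm}

\begin{proof}
Let $g$ be a compact family in $\Diff_c(U)$. Suppose that there is a homotopy $\omega_t$ in $\cS_{[\omega]}$ from the family $\omega_0=g^*\omega$ to the constant family $\omega_1=\omega$. We claim that $g$ is null-homotopic.

Moser's argument gives a family of isotopies $\psi_t$ of $X$ with $\psi_0=\mathrm{id}$ and $\psi_t^*\omega_t=\omega_0$. Then $(g\circ\psi_t^{-1})^*\omega=\omega_t$. Lifting $\psi_t$ to $\R^4$, starting at the identity, we see that $g^{(4)}$ is homotopic in $\cD_4$ to a family in $\cG_4$.

Suppose that $g^{(j)}$ is homotopic in $\cD_j$ to a family $f$ in $\cG_j$, where $j\geq2$. By Lemma \ref{Unwrap}, $g^{(j-1)}$ is homotopic to $\partial_rf$. By Proposition \ref{Slow}, it is then homotopic to a family in $\cG_{j-1}$. After three steps we find that $g=g^{(1)}$ is homotopic in $\cD_1$ to a family in $\cG_1$. This group is weakly contractible and $\Diff_c(U)\to\cD_1$ is a weak equivalence, so the claim follows for families over spheres.

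In a group, a freely null-homotopic based map is based null-homotopic. This proves the theorem for $k\geq1$. For $k=0$, suppose that $g_1^*\omega$ and $g_2^*\omega$ lie in the same component. Pulling back by $g_2^{-1}$ shows that $(g_1g_2^{-1})^*\omega$ lies in the component of $\omega$. By the claim, $g_1g_2^{-1}$ is isotopic to the identity.
\end{proof}

\begin{thm}\label{Main}
Let $a\in H^2(X;\R)$ with $a^2\neq0$, and let $\omega$ be its constant representative. If the mapping tori of $f,f'\in\Diff_c(U)$ have different values of $\Theta$, then $f^*\omega$ and $f'^*\omega$ lie in different path components of $\cS_a$. The space $\cS_a$ has infinitely many path components.
\end{thm}

\begin{proof}
The form $\omega$ is symplectic because $a^2\neq0$. The first claim follows from Theorem \ref{Injective} and Lemma \ref{Invariant}, and the second then follows from Corollary \ref{Infinite}.
\end{proof}

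\begin{rem}
The component of $\omega$ is not contractible either. Lemma \ref{Unwrap} with $i=0$ and $j=1$ shows that $\pi_k\Diff_c(\R^4)\to\pi_k\cD_1$ is split injective. Using Kontsevich's classes, Watanabe \cite{Wa18} proved that $\pi_k\Diff_c(\R^4)\otimes\Q\neq0$ for $k=1,4,8$. By Theorem \ref{Injective}, the group $\pi_k(\cS_a,\omega)$ contains an element of infinite order for these $k$.
\end{rem}

\appendix
\section{Local forms}

Let $M$ be one of the manifolds with corners $\wt V_m$, $\wt V_0\times\wt V_1$, $C(E)$ or $S(E)$, where $E=E(k)$. For each parameter sphere $S^m$ that occurs, let $F_m\subset M$ be the closed set where no point lies in the interior of $\wt V_m$. Local forms on $M$ and the compact Hausdorff quotient $\wh M$ are defined as before.

\begin{lem}\label{deRham}
Let $L$ be a flat line bundle on $\wh M$.
\begin{itemize}
\item[(i)] The complex of local forms with values in $L$ computes $H^*(\wh M;L)$.
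\item[(ii)] Every local form on $S(E)$ extends to a local form on $C(E)$.
\item[(iii)] The integral of a local form of top degree over $\wt V_m$ or $\wt V_0\times\wt V_1$ depends only on its cohomology class.
\end{itemize}
\end{lem}

\begin{proof}
Let $y\in\wh M$, and let $J$ be the set of those $m$ for which the preimage of $y$ lies in $F_m$. This preimage has a basis of neighbourhoods $O\times\prod_{m\in J}S^m$, where $O$ is a coordinate ball in a manifold with corners. The germs of local forms along it are exactly the germs of forms pulled back from $O$. By the Poincar\'e lemma, the local forms are therefore the global sections of a resolution of $L$ on $\wh M$. Bump functions on $O$ are local, so the sheaves in this resolution are fine. This proves (i).

For (ii), extend the form in each $O$ and patch the extensions with a local partition of unity.

For (iii), note that each boundary face is a product with some $S^m$, and that a local form is pulled back there along the projection forgetting this factor. By Stokes' theorem, the differential of a local form has integral zero.
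\end{proof}

\end{document}
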